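\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\mean}[1]{\langle#1\rangle}

\begin{document}
\title{On the positive part of Hofer's norm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
  The positive and negative parts of Hofer's norm are shown to vanish identically on the Hamiltonian group of $S^{2}\times\Sigma\times N$, where $\Sigma$ is a closed surface of positive genus and $N$ is any closed symplectic manifold. This gives a negative answer, in every even dimension at least four, to the question of whether their sum is always non-degenerate, which goes back to Eliashberg and Polterovich. The construction also produces non-contractible Hamiltonian loops of arbitrarily small positive length.
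\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold, and write $\mean{F}$ for the mean value of a function $F$ with respect to the symplectic volume. The Hofer length \cite{Hof90} of a time-dependent Hamiltonian $H$ is the sum of its \emph{positive} and \emph{negative lengths}:
\begin{equation*}
  \ell^{+}(H):=\int_{0}^{1}(\max H_{t}-\mean{H_{t}})\,dt,\qquad \ell^{-}(H):=\ell^{+}(-H).
\end{equation*}
For $\phi\in\Ham(M)$, the Hofer norm $\norm{\phi}$ is the infimum of $\ell^{+}+\ell^{-}$ over the Hamiltonians whose time-1 map $\phi_{H}$ equals $\phi$. Its \emph{positive} and \emph{negative parts} are:
\begin{equation*}
  \rho^{\pm}(\phi):=\inf\set{\ell^{\pm}(H):\phi_{H}=\phi},
\end{equation*}
so that $\rho^{-}(\phi)=\rho^{+}(\phi^{-1})$. The sum $\rho^{+}+\rho^{-}$ is a conjugation-invariant seminorm. Since $\Ham(M)$ is a simple group \cite{Ban78}, this seminorm is either non-degenerate or zero.

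These quantities go back to Eliashberg and Polterovich \cite{ElP93}. For compactly supported maps of $\R^{2n}$, the analogous sum is non-degenerate by the work of Viterbo \cite{Vit92}. The problem of whether it is non-degenerate on every closed manifold is discussed in \cite[Chapter 7]{Pol01} and studied by McDuff in \cite{McD02}. She proves non-degeneracy for weakly exact manifolds and for $\mathbb{C}P^{n}$, and gives an example where the sum differs from Hofer's norm. To our knowledge, the general problem has remained open. We resolve it in the negative:

\begin{theorem}\label{theorem:main}
  Let $\Sigma$ be a closed connected oriented surface of positive genus, and let $N$ be a closed connected symplectic manifold, possibly a point. For all area forms on $S^{2}$ and $\Sigma$, both $\rho^{+}$ and $\rho^{-}$ vanish identically on $\Ham(S^{2}\times\Sigma\times N)$.
\end{theorem}

Equivalently, every Hamiltonian diffeomorphism of such a product is generated by a non-negative Hamiltonian with arbitrarily small integral. Note that, by McDuff's results, $\rho^{+}+\rho^{-}$ is non-degenerate on each of $S^{2}$ and $\Sigma$.

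The proof is given in \S\ref{sec:twist}, using two lemmas established in \S\ref{sec:proofs}. Related ideas appear in the work of Cant and Zhang \cite{CZ24}. They combine the infinitesimal displacement of \cite{LS94,Gur08} with stabilization by a torus to show that thin neighbourhoods of a symplectic submanifold have small spectral capacity. As they also explain, small open sets can nevertheless carry flows with large mean value and large Hofer norm; compare \cite{Ost03}.

We use loosely analogous ingredients to shorten paths. Infinitesimal displacement lets us move the mean value carried by a thin neighbourhood of the symplectic submanifold $\mathrm{pt}\times\Sigma\times N$ at almost no cost. We use it to fill the gap between a Hamiltonian and its maximum. A supply of such thin Hamiltonians is extracted from a long twist of $S^{2}$, and stabilization by $\Sigma$ is used to undo the twist.

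\subsection{Note on conventions}
\label{sec:conventions}

Hamiltonian vector fields satisfy $\omega(X_{H},\cdot)=-\dd H$. We set:
\begin{equation*}
  d(\phi,\psi):=\norm{\psi^{-1}\phi},\qquad d^{+}(\phi,\psi):=\rho^{+}(\psi^{-1}\phi).
\end{equation*}
The second function is not symmetric. The following standard properties are reviewed in Appendix \ref{sec:appendix}.
\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Both $\rho^{+}$ and $\norm{\cdot}$ are subadditive and invariant under conjugation by symplectomorphisms, and $\rho^{+}\le\norm{\cdot}$.
\item\label{D2} The function $d^{+}$ is bi-invariant, satisfies the triangle inequality, and $d^{+}(\phi\phi',\psi\psi')\le d^{+}(\phi,\psi)+d^{+}(\phi',\psi')$. The same holds for $d$.
\item\label{D3} $d^{+}(\phi_{H},\phi_{K})\le\ell^{+}(H-K)$ and $d(\phi_{H},\phi_{K})\le(\ell^{+}+\ell^{-})(H-K)$.
\end{enumerate}

From now on $M=S^{2}\times Y$, where $Y$ is a closed connected symplectic manifold or a point. After rescaling $\omega$, the sphere has area $1$. It has cylindrical coordinates $x\in[0,1]$ and $\theta\in\R/\Z$, with area form $\dd x\wedge\dd\theta$. We put:
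\begin{equation*}
  u:=x-\tfrac{1}{2},\qquad D(s):=\set{x\le s}\subset S^{2}.
\end{equation*}
The half-turn $r(u,\theta)=(-u,-\theta)$ is an involution in $\Ham(S^{2})$. We identify $g\in\Ham(S^{2})$ with $g\times\id\in\Ham(M)$. Upper bounds for $\rho^{+}$ on the sphere remain valid on $M$.

For a smooth function $f$ on $[0,1]$, the \emph{twist} $\tau(f)$ is the time-1 map of $f(x)$. Thus $\tau(f_{1}+f_{2})=\tau(f_{1})\tau(f_{2})$. Let $Z$ be the group of symplectomorphisms $z$ of $M$ with $x\circ z=x$. It contains the twists, and each of its elements commutes with every twist. For $S\subset\Ham(S^{2})$, let $W(S,n)\subset\Ham(M)$ be the set of products of $n$ elements of the form:
\begin{equation*}
  zg^{\pm1}z^{-1},\qquad z\in Z,\quad g\in S.
\end{equation*}

\subsection{The quadratic twist}
\label{sec:twist}

The main estimate says that multiplying by a long quadratic twist makes the positive part small, uniformly over words of a fixed length.

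\begin{lemma}\label{lemma:absorb}
  For every finite set $S\subset\Ham(S^{2})$ and every $n\ge1$:
  \begin{equation*}
    \lim_{t\to+\infty}\ \sup_{b\in W(S,n)}\rho^{+}\big(b\,\tau(tu^{2}))=0.
  \end{equation*}
\end{lemma}

The second lemma compares the twist itself with a word of length four. A smooth map $q:Y\to\R/\Z$ has a symplectic vector field $X_{q}$. For a second such map $p$, the bracket $\set{p,q}:=\dd p(X_{q})$ is a real function, whose mean can be non-zero.

\begin{lemma}\label{lemma:commutator}
  Let $p,q:Y\to\R/\Z$ be smooth, let $\lambda=\mean{\set{p,q}}$, and suppose $\set{p,q}\le\lambda+\delta$ everywhere. Then there is $b\in W(\set{r},4)$ with:
  \begin{equation*}
    d^{+}\big(b,\tau(2\lambda u^{2}))\le\delta/2.
  \end{equation*}
\end{lemma}

These are proved in \S\ref{sec:proof-absorb} and \S\ref{sec:proof-commutator}. Together they give a criterion for degeneracy.

\begin{theorem}\label{theorem:criterion}
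  Suppose that for every $\delta>0$ there are smooth maps $p,q:Y\to\R/\Z$ satisfying:
  \begin{equation}\label{eq:criterion}
    \mean{\set{p,q}}\ge1/\delta\quad\text{and}\quad\max\set{p,q}\le\mean{\set{p,q}}+\delta.
  \end{equation}
  Then $\rho^{+}$ and $\rho^{-}$ vanish identically on $\Ham(S^{2}\times Y)$.
\end{theorem}
\begin{proof}
  Fix $g\in\Ham(S^{2})$. Given $\delta$, choose $p,q$ as in \eqref{eq:criterion}, and let $\lambda,b$ be as in Lemma \ref{lemma:commutator}. Writing $g=(gb^{-1})b$ and using \ref{D2}, we get:
  \begin{equation*}
    \rho^{+}(g)\le\delta/2+\rho^{+}\big(gb^{-1}\tau(2\lambda u^{2})).
  \end{equation*}
  Here $gb^{-1}\in W(\set{g,r},5)$ and $\lambda\ge1/\delta$. By Lemma \ref{lemma:absorb}, the right-hand side tends to zero with $\delta$. Hence $\rho^{+}$, computed in $M$, vanishes on the subgroup $\Ham(S^{2})$.

  The zero set of $\rho^{+}+\rho^{-}$ is therefore a non-trivial normal subgroup of $\Ham(M)$. By Banyaga's simplicity theorem \cite{Ban78}, it is the whole group.
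\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
  Condition \eqref{eq:criterion} is preserved by pulling back from $\Sigma$ to $\Sigma\times N$, so it suffices to verify it on $\Sigma$. Let $A$ be the area of $\Sigma$, and fix an integer $k\ge A/\delta$.

  By Moser's theorem, for any $0<A'<A$ there is an embedded annulus $[0,1]\times\R/\Z$ in $\Sigma$ with non-separating core and area form $A'\dd s\wedge\dd t$. Choose a smooth $\kappa:[0,1]\to[0,1]$ which equals $0$ near $0$, equals $1$ near $1$, and satisfies $\kappa'\le1+\eta$. Let $p=\kappa(s)\bmod1$ on the annulus and $p=0$ elsewhere.

  Since the core is non-separating, $H^{1}(\Sigma;\Z)$ surjects onto the first cohomology of the annulus. Thus $q=-kt$ extends to a smooth map $\Sigma\to\R/\Z$. The bracket $\set{p,q}$ equals $k\kappa'(s)/A'$ on the annulus and vanishes elsewhere. Its mean is $k/A$, and its maximum is at most $k(1+\eta)/A'$. Taking $\eta$ small and $A'$ close to $A$ gives \eqref{eq:criterion}.
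\end{proof}

\emph{Remark.} Theorem \ref{theorem:criterion} also applies to $Y=T^{2m}$ with any linear symplectic form, since suitable integer multiples of two coordinates have a large constant bracket.

\subsection{Contrast with the two-sphere}

Lemma \ref{lemma:absorb} makes no assumption on $Y$. Taking $Y$ to be a point gives:

\begin{theorem}\label{theorem:sphere}
  For every $g\in\Ham(S^{2})$, the quantity $\rho^{+}(g\,\tau(tu^{2}))$, computed on $S^{2}$, tends to zero as $t\to+\infty$.\hfill$\square$
\end{theorem}

On the other hand, $u^{2}$ vanishes on the equator and has mean $1/12$, so $\norm{\tau(tu^{2})}\ge t/12$ on the sphere by \cite{Pol98}. This growth disappears on $S^{2}\times T^{2}$. There one can take $\set{p,q}$ constant, and the proof of Lemma \ref{lemma:commutator} shows that $\tau(2\lambda u^{2})$ is exactly a product of four conjugates of $r$.

\subsection{Loops of small positive length}

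Floer theory does bound $\ell^{+}(H)+\ell^{-}(K)$ from below when $H$ and $K$ generate \emph{homotopic} paths from $\id$ to a given $\phi\ne\id$. Theorem \ref{theorem:main} therefore has a consequence for the fundamental group.

\begin{theorem}\label{theorem:loops}
  Let $\Sigma$ be as in Theorem \ref{theorem:main}. For every $\epsilon>0$ there is a non-contractible loop in $\Ham(S^{2}\times\Sigma)$ whose positive length is less than $\epsilon$.
\end{theorem}
\begin{proof}
  Let $c(H)$ be the spectral invariant of the fundamental class for the mean-normalization of $H$. We use three facts from \cite{Oh05}; see also \cite{Sch00}. The number $c(H)$ depends only on the homotopy class of the path with fixed endpoints. It satisfies $c(H)\le\ell^{+}(H)$. Finally:
  \begin{equation*}
    \gamma(\phi):=\inf\set{c(H)+c(\bar{H}):\phi_{H}=\phi}>0\quad\text{for }\phi\ne\id,
  \end{equation*}
  where $\bar{H}$ generates the inverse path.

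  Fix $\phi\ne\id$. Theorem \ref{theorem:main} provides $H,K$ with $\phi_{H}=\phi$, $\phi_{K}=\phi^{-1}$, and $\ell^{+}(H)+\ell^{+}(K)<\min\set{\epsilon,\gamma(\phi)}$. The loop $\phi_{K}^{t}\phi_{H}^{t}$ has positive length less than $\epsilon$. If it were contractible, then $c(\bar{H})=c(K)$, and so $\gamma(\phi)\le\ell^{+}(H)+\ell^{+}(K)$, a contradiction.
\end{proof}

\subsection{Related constructions and questions}

The redistribution of mean value in \S\ref{sec:thin} rests on a commutator trick of Sikorav \cite{Sik90}. Versions of this trick have been used on surfaces in \cite{CGHS24,PS23,BFPS24}. The doubling construction in \S\ref{sec:doubling} replaces discs by rectangles, as in Traynor's packing constructions \cite{Tra95}. Commutators and Hofer geometry are also used to fill volume exactly in Edtmair's work on packing stability \cite{Edt25}. The maps in \S\ref{sec:proof-commutator} are suspensions of the rotation of the sphere, of the kind used for stable displacement in \cite{Pol98,EnP09}.

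Condition \eqref{eq:criterion} forces $H^{1}(Y;\R)\ne0$, so none of our examples is simply connected.

\begin{question}
  Does $\rho^{+}+\rho^{-}$ vanish on $S^{2}\times S^{2}$ when the factors have different areas?
\end{question}

\begin{question}
  Is the quantity in Theorem \ref{theorem:sphere} equal to zero for all sufficiently large $t$?
\end{question}

\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Lemma \ref{lemma:absorb}}
\label{sec:proof-absorb}

There are three steps. The first shows that multiplying by a twist concentrated near a pole makes the positive part of any fixed map small. The second produces a large family of maps with small positive part. The third uses this family to split a concentrated twist off the quadratic one. The first two steps take place on $S^{2}$.

We will repeatedly use the following inequality, valid for all Hamiltonian diffeomorphisms $b_{1},b_{2}$ of $S^{2}$ or of $M$:
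\begin{equation}\label{eq:split}
  \rho^{+}\big(b_{1}b_{2}\,\tau(f_{1}+f_{2}))\le\rho^{+}\big(b_{1}\tau(f_{1}))+\rho^{+}\big(b_{2}\tau(f_{2})).
\end{equation}
It follows from \ref{D1}, since the map on the left is conjugate to $\tau(f_{1})b_{1}\cdot b_{2}\tau(f_{2})$, and $\tau(f_{1})b_{1}$ is conjugate to $b_{1}\tau(f_{1})$.

\subsubsection{Thin neighbourhoods of a pole}
\label{sec:thin}

A sequence of smooth functions $e_{j}:[0,1]\to[0,\infty)$ is called \emph{concentrating} if $\int_{0}^{1}e_{j}\,dx=1$ and $e_{j}$ is supported in $[0,a_{j}]$, where:
\begin{equation*}
  a_{j}\to0\quad\text{and}\quad a_{j}\max e_{j}\to1.
\end{equation*}

\begin{proposition}\label{prop:thin}
  Let $e_{j}$ be a concentrating sequence. For every $g\in\Ham(S^{2})$ there is $c_{0}\ge0$ such that, for each $c\ge c_{0}$:
  \begin{equation*}
    \lim_{j\to\infty}\rho^{+}\big(g\,\tau(ce_{j}))=0.
  \end{equation*}
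\end{proposition}
\begin{proof}
  The autonomous maps generate a non-trivial normal subgroup of the simple group $\Ham(S^{2})$, so $g$ is a finite product of them. By \eqref{eq:split} we may assume $g=\phi_{G}$ with $G$ autonomous. Put $c_{0}=\max G-\mean{G}$. For $c\ge c_{0}$, the function $K=c+\mean{G}-G$ is non-negative, has mean $c$, and generates $g^{-1}$. We must show that $d^{+}(\tau(ce_{j}),\phi_{K})\to0$.

  Fix $\epsilon>0$. Divide the square $0<x,\theta<1$ by a finite grid into open rectangles $P$, on each of which $K$ varies by at most $\epsilon$. Write $|P|$ for the area of $P$ and $c_{P}$ for the integral of $K$ over $P$. Then $c_{P}\ge0$ and $\sum c_{P}=c$.

  We claim that, for each $P$ and all large $j$, there is a smooth function $H_{P,j}$ with compact support in $P$ such that:
  \begin{equation}\label{eq:spread}
    \mean{H_{P,j}}=c_{P},\qquad\max H_{P,j}\to\frac{c_{P}}{|P|},\qquad d\big(\tau(c_{P}e_{j}),\phi_{H_{P,j}})\to0.
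  \end{equation}
  Granting this, let $H_{j}=\sum_{P}H_{P,j}$. The summands have disjoint supports, so $d(\tau(ce_{j}),\phi_{H_{j}})\to0$ by \ref{D2}. Moreover $\mean{H_{j}-K}=0$, and $H_{j}-K\le2\epsilon$ for large $j$. By \ref{D3}:
  \begin{equation*}
    \limsup_{j\to\infty}d^{+}(\tau(ce_{j}),\phi_{K})\le2\epsilon,
  \end{equation*}
  which proves the proposition.

  To prove the claim, write $P=(x_{0},x_{1})\times(\theta_{0},\theta_{1})$. Let $k=k_{j}$ be the largest integer with $ka_{j}<|P|$. Cut $P$ along meridians into $k$ open strips of equal width, numbered by increasing $\theta$. Each strip has area greater than $a_{j}$. The rotation $\Psi$ through $(\theta_{1}-\theta_{0})/k$ takes each strip but the last to its successor, and $\norm{\Psi}\le1/k$.

  Let $\Gamma$ be the meridian $\set{\theta=\theta_{0}}$, including both poles. Choose a smooth function on $S^{2}$ whose derivative along this arc is nowhere zero. Its Hamiltonian vector field is transverse to $\Gamma$, so its flow displaces $\Gamma$ for all small positive times. Hence $\Gamma$ has open disc neighbourhoods which are displaced by maps of arbitrarily small Hofer norm. Any such neighbourhood contains $D(a_{j})$ and the first strip once $j$ is large. We can therefore choose open discs $V_{j}$ containing both sets and displaced by maps $\psi_{j}$ with $\norm{\psi_{j}}\to0$.

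  By Moser's theorem, there is a Hamiltonian diffeomorphism $h$, compactly supported in $V_{j}$, which takes $D(a_{j})$ into the first strip. For $1\le i\le k$ define:
  \begin{equation*}
    F_{i}=\frac{c_{P}}{k}\,e_{j}(x)\circ h^{-1}\circ\Psi^{1-i},\qquad\phi_{i}=\phi_{F_{i}},\qquad H_{P,j}=\sum_{i=1}^{k}F_{i}.
  \end{equation*}
  The function $F_{i}$ is supported in the $i$th strip. The first two parts of \eqref{eq:spread} follow, because $ka_{j}\to|P|$ and $a_{j}\max e_{j}\to1$.

  We have $\phi_{1}^{k}=h\,\tau(c_{P}e_{j})h^{-1}$, and both $h$ and $\tau(c_{P}e_{j})$ are supported in $V_{j}$. Lemma \ref{lemma:EP} gives:
  \begin{equation*}
    d(\tau(c_{P}e_{j}),\phi_{1}^{k})\le4\norm{\psi_{j}}.
  \end{equation*}
  The maps $\phi_{i}$ commute, and $\Psi\phi_{i}\Psi^{-1}=\phi_{i+1}$ for $i<k$. With $\Phi=\prod_{i<k}\phi_{i}^{k-i}$, we obtain Sikorav's identity:
  \begin{equation*}
    \Psi\Phi\Psi^{-1}\Phi^{-1}=\phi_{1}^{-k}\phi_{1}\phi_{2}\cdots\phi_{k}.
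  \end{equation*}
  Hence $d(\phi_{1}^{k},\phi_{H_{P,j}})\le2\norm{\Psi}\le2/k$. This proves the last part of \eqref{eq:spread}.
\end{proof}

\subsubsection{Doubling a twist}
\label{sec:doubling}

A smooth function $f:[0,1]\to[0,\infty)$ is called \emph{admissible} if it is non-increasing, is constant near $0$, and vanishes on a neighbourhood of $[\frac12,1]$. The superlevel sets of $f(x/2)$ have twice the area of those of $f(x)$. We will fit two copies of the latter function under the former, one layer at a time.

\begin{proposition}\label{prop:doubling}
  For every $\epsilon>0$ there are $g_{1},g_{2}\in\Ham(S^{2})$ such that every admissible $f$ satisfies:
  \begin{equation*}
    d^{+}\big(g_{1}\tau(f)g_{1}^{-1}\,g_{2}\tau(f)g_{2}^{-1},\ \tau(f(x/2)))\le\epsilon.
  \end{equation*}
\end{proposition}

It is essential that $g_{1}$ and $g_{2}$ do not depend on $f$. The proof uses two lemmas about the slit discs:
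\begin{equation*}
  U(s):=\set{0<x<s,\ 0<\theta<1}.
\end{equation*}

\begin{lemma}\label{lemma:slit}
  If $0<s<s'<\frac12$, then there are $h\in\Ham(S^{2})$ of arbitrarily small Hofer norm with $h(D(s))\subset U(s')$.
\end{lemma}
\begin{proof}
  On the open disc $\set{x<s'}$, use the Darboux coordinates $\xi+i\zeta=\sqrt{x/\pi}\,e^{2\pi i\theta}$. The complement of $U(s')$ in this disc is the radius $R=\set{\xi\ge0,\ \zeta=0}$. The disc $D(s)$ has radius $\xi_{0}=\sqrt{s/\pi}<1$.

  Choose a smooth $v(\xi)\ge0$ which has compact support in the open diameter and equals $1$ on $[0,\xi_{0}]$. Choose a smooth $\kappa(\zeta)$ with $\kappa(0)=0$ and $\kappa'(0)=1$. Both the support and the uniform norm of $\kappa$ can be made as small as we like. Then $H=-v(\xi)\kappa(\zeta)$ has compact support in $\set{x<s'}$ and arbitrarily small oscillation.

  The flow of $H$ preserves the $\xi$-axis, on which it solves $\dot{\xi}=v(\xi)$. Thus $\phi_{H}(R)\cap D(s)=\emptyset$, and $h=\phi_{H}^{-1}$ has the required property.
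\end{proof}

\begin{lemma}\label{lemma:squeeze}
  For every $\delta>0$ there is $g\in\Ham(S^{2})$ with the following property. For every compact $E\subset U(\frac12)$ there is $g_{E}\in\Ham(S^{2})$ such that $d(g,g_{E})\le\delta$ and:
  \begin{equation*}
    g_{E}(x,\theta)=(2x,\theta/2)\quad\text{on }E.
  \end{equation*}
\end{lemma}
\begin{proof}
  Regard $\theta$ as a number in $(0,1)$. The embeddings $\iota_{t}(x,\theta)=(2^{t}x,2^{-t}\theta)$, $t\in[0,1]$, take $U(\frac12)$ into the open unit square. They follow the flow of the Hamiltonian $-(\log2)x\theta$.

  For small $\eta>0$, choose a smooth function $\mu_{\eta}$ with compact support in $(0,1)$, such that $0\le\mu_{\eta}(s)\le s$ and $\mu_{\eta}(s)=s$ on $[\eta,1-\eta]$. Fix $0<\sigma<\min\set{\delta/3,1/2}$, and a smooth cut-off $\nu:[0,1]\to[0,1]$ which equals $1$ on $[0,2^{-\sigma}]$ and $0$ near $1$. Define smooth functions on $S^{2}$ by:
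  \begin{equation*}
    G_{\eta}=-(\log2)\mu_{\eta}(x)\mu_{\eta}(\theta),\qquad K_{\eta}=\nu(x)\nu(\theta)G_{\eta}.
  \end{equation*}
  The oscillation of $G_{\eta}$ is less than $1$, and $K_{\eta}$ converges uniformly as $\eta\to0$. By \ref{D3}, there is $\eta_{0}$ such that $g:=\phi^{1-2\sigma}_{K_{\eta_{0}}}$ is within Hofer distance $\sigma$ of $\phi^{1-2\sigma}_{K_{\eta}}$ for all $\eta\le\eta_{0}$.

  Given $E$, choose $\eta\le\eta_{0}$ so that the compact set $\bigcup_{t}\iota_{t}(E)$ lies in $(\eta,1-\eta)^{2}$. For $t\in[\sigma,1-\sigma]$ we also have $\iota_{t}(E)\subset(0,2^{-\sigma})^{2}$. Therefore:
  \begin{equation*}
    g_{E}:=\phi^{\sigma}_{G_{\eta}}\,\phi^{1-2\sigma}_{K_{\eta}}\,\phi^{\sigma}_{G_{\eta}}
  \end{equation*}
  agrees with $\iota_{1}$ on $E$, and $d(g,g_{E})\le3\sigma<\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:doubling}]
  Let $\delta=\epsilon/8$, and take $g$ from Lemma \ref{lemma:squeeze}. Let $\Theta$ be the rotation $\theta\mapsto\theta+\frac12$. We show that $g_{1}=g$ and $g_{2}=\Theta g$ work.

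  Let $f$ be admissible, and extend it to $\R$ by constants. For small $\eta>0$, apply a partition of unity to $f'$ and integrate. This gives a finite sum $f=\sum f_{i}$ of smooth non-increasing functions on $\R$ such that:
  \begin{equation*}
    f_{i}=m_{i}\text{ on }(-\infty,s_{i}-\eta],\qquad f_{i}=0\text{ on }[s_{i},\infty).
  \end{equation*}
  Here $0<s_{i}<\frac12-\eta$, and the constants $m_{i}\ge0$ sum to $f(0)$.

  By Lemma \ref{lemma:slit}, choose $h_{i}$ with $h_{i}(D(s_{i}))\subset U(s_{i}+\eta)$ and $\sum\norm{h_{i}}\le\delta$. Let $E=\bigcup h_{i}(D(s_{i}))$, and define:
  \begin{equation*}
    F_{i}=f_{i}(x)\circ(g_{E}h_{i})^{-1},\qquad H_{i}=F_{i}+F_{i}\circ\Theta^{-1}.
  \end{equation*}
  Then $0\le F_{i}\le m_{i}$, and $F_{i}$ is supported in:
  \begin{equation}\label{eq:support}
    \set{0<x<2s_{i}+2\eta,\ 0<\theta<\tfrac12}.
  \end{equation}
  Take all products below in the order of the index $i$, and put $\Phi=\prod\phi_{F_{i}}$. Since $\phi_{F_{i}}=g_{E}h_{i}\tau(f_{i})h_{i}^{-1}g_{E}^{-1}$, property \ref{D2} gives:
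  \begin{equation*}
    d(\Phi,g\,\tau(f)g^{-1})\le2\sum\norm{h_{i}}+2d(g,g_{E})\le4\delta.
  \end{equation*}
  By \eqref{eq:support}, the support of each $F_{i}$ is disjoint from that of each $F_{l}\circ\Theta^{-1}$. Hence $\prod\phi_{H_{i}}=\Phi\cdot\Theta\Phi\Theta^{-1}$, and:
  \begin{equation}\label{eq:first}
    d\Big(g_{1}\tau(f)g_{1}^{-1}\,g_{2}\tau(f)g_{2}^{-1},\ \prod\phi_{H_{i}})\le8\delta=\epsilon.
  \end{equation}

  Now let $K_{i}(x)=f_{i}(x/2-2\eta)$. This function is non-negative, and equals $m_{i}$ for $x\le2s_{i}+2\eta$. Thus $H_{i}\le K_{i}$, by \eqref{eq:support}. The means satisfy:
  \begin{equation*}
    \mean{K_{i}}=2\int_{-2\eta}^{1/2-2\eta}f_{i}\,dx\le2\int_{0}^{1}f_{i}\,dx+4\eta m_{i}=\mean{H_{i}}+4\eta m_{i}.
  \end{equation*}
  Consequently $\ell^{+}(H_{i}-K_{i})\le4\eta m_{i}$. By \ref{D2} and \ref{D3}:
  \begin{equation}\label{eq:second}
    d^{+}\Big(\prod\phi_{H_{i}},\ \tau(f(x/2-2\eta)))\le4\eta f(0).
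  \end{equation}
  Finally, $f(x/2-2\eta)$ converges uniformly to $f(x/2)$ as $\eta\to0$, so the corresponding twists converge in Hofer's metric. Combining \eqref{eq:first} with \eqref{eq:second} and letting $\eta\to0$ proves the proposition.
\end{proof}

\subsubsection{Extracting a concentrated twist}

For a function $f$ on $[0,1]$, define:
\begin{equation*}
  Tf(x):=2f(x)-f(x/2).
\end{equation*}
The words \emph{even} and \emph{odd} will refer to the reflection $u\mapsto-u$. We write $F\equiv G$ if the even part of $F-G$ is constant.

Consider first $f_{0}(x)=\frac43\max\set{\frac12-x,0}^{2}$. The even part of $2f_{0}$ is $\frac43u^{2}$. The even part of $f_{0}(x/2)=\frac13(\frac12-u)^{2}$ is $\frac13u^{2}+\frac1{12}$. Hence:
\begin{equation}\label{eq:Tf0}
  Tf_{0}\equiv u^{2}.
\end{equation}

Next, for $j\ge1$, choose a smooth $\chi_{j}:\R\to[0,1]$ which vanishes for $x\ge\frac12+\frac1{4j}$ and satisfies $\chi_{j}(x)+\chi_{j}(1-x)=1$. On $[0,1]$, set:
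\begin{equation*}
  e_{j}(x)=2^{j+1}\chi_{j}(2^{j}x),\qquad w_{j}(x)=\sum_{i=1}^{j}2^{i}\chi_{j}(2^{i}x).
\end{equation*}
The sequence $e_{j}$ is concentrating, with $a_{j}=2^{-j}(\frac12+\frac1{4j})$. The function $w_{j}$ is supported in $[0,\frac38]$. The sum defining $Tw_{j}$ telescopes, and the even part of $\chi_{j}$ is constant, so:
\begin{equation}\label{eq:Tw}
  Tw_{j}=e_{j}-2\chi_{j}\equiv e_{j}.
\end{equation}

\begin{proof}[Proof of Lemma \ref{lemma:absorb}]
  Fix $S$, $n$ and $\epsilon>0$. We make three choices, in this order.
  \begin{enumerate}
  \item Choose $g_{1},g_{2}$ by Proposition \ref{prop:doubling}. Put $S'=S\cup\set{r,g_{1},g_{2}}$ and $m=n+6$.
  \item By Proposition \ref{prop:thin}, choose $c\ge0$ and then $j$ so that $\rho^{+}(g^{\pm1}\tau(ce_{j}))\le\epsilon/m$ for all $g\in S'$. Put $C=mc$.
  \item Choose $t_{0}>0$ so that $tf_{0}-Cw_{j}$ is non-increasing for all $t\ge t_{0}$. This is possible because $f_{0}'\le-\frac13$ on $[0,\frac38]$.
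  \end{enumerate}
  Elements of $Z$ commute with $\tau(ce_{j})$. By \ref{D1}, the bound in the second choice therefore also holds for all $Z$-conjugates of $g^{\pm1}$. Applying \eqref{eq:split} repeatedly gives:
  \begin{equation}\label{eq:words}
    \rho^{+}\big(b'\tau(Ce_{j}))\le\epsilon\quad\text{for all }b'\in W(S',m).
  \end{equation}

  Let $t\ge t_{0}$. The function $tf_{0}-Cw_{j}$ is continuous, non-increasing, and zero on $[\frac12,1]$. It is therefore a uniform limit of admissible functions. By \eqref{eq:Tf0} and \eqref{eq:Tw}:
  \begin{equation*}
    T(tf_{0}-Cw_{j})\equiv tu^{2}-Ce_{j}.
  \end{equation*}
  Since $T$ is continuous in the uniform norm, there is an admissible $f$ with:
  \begin{equation}\label{eq:decomposition}
    Tf=tu^{2}-Ce_{j}+o+v,
  \end{equation}
  where $o$ is smooth and odd, and $v$ is smooth and even with $\max v-\min v\le\epsilon$.

  Proposition \ref{prop:doubling} says that the map:
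  \begin{equation*}
    \Xi=\tau(f(x/2))^{-1}\,g_{1}\tau(f)g_{1}^{-1}\,g_{2}\tau(f)g_{2}^{-1}
  \end{equation*}
  satisfies $\rho^{+}(\Xi)\le\epsilon$. Moving the three twists to the right conjugates each of the other four factors by a twist. Thus $\Xi=b_{1}\tau(Tf)$ with $b_{1}\in W(S',4)$. Since $o$ is odd:
  \begin{equation*}
    \tau(o)=\big(\tau(o/2)\,r\,\tau(o/2)^{-1})\,r\in W(S',2).
  \end{equation*}
  Put $b_{2}=b_{1}\tau(o)\in W(S',6)$. By \eqref{eq:decomposition}, $b_{2}\tau(tu^{2}-Ce_{j})=\Xi\,\tau(-v)$, and so:
  \begin{equation}\label{eq:remainder}
    \rho^{+}\big(b_{2}\tau(tu^{2}-Ce_{j}))\le2\epsilon.
  \end{equation}

  For any $b\in W(S,n)$ we have $bb_{2}^{-1}\in W(S',m)$. Hence \eqref{eq:split}, \eqref{eq:words} and \eqref{eq:remainder} give:
  \begin{equation*}
    \rho^{+}\big(b\,\tau(tu^{2}))\le\rho^{+}\big(bb_{2}^{-1}\tau(Ce_{j}))+\rho^{+}\big(b_{2}\tau(tu^{2}-Ce_{j}))\le3\epsilon.
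  \end{equation*}
  Since $t_{0}$ does not depend on $b$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma \ref{lemma:commutator}}
\label{sec:proof-commutator}

Lift $p$ and $q$ to real functions $\tilde{p}$ and $\tilde{q}$ on the universal cover $\tilde{Y}$. Write $\varphi_{p}^{t}$ and $\varphi_{q}^{t}$ for the flows of $X_{p}$ and $X_{q}$, on either $Y$ or $\tilde{Y}$. The Hamiltonian $u\tilde{p}$ on $S^{2}\times\tilde{Y}$ has the complete flow:
\begin{equation*}
  (u,\theta,y)\mapsto\big(u,\ \theta+t\tilde{p}(y),\ \varphi_{p}^{tu}(y)).
\end{equation*}
Deck transformations change $\tilde{p}$ by integers. The time-1 map $\tilde{\beta}$ therefore descends to a symplectomorphism $\beta\in Z$. In the same way, $u\tilde{q}$ defines maps $\tilde{\alpha}$ and $\alpha\in Z$.

The half-turn $r$ changes the sign of $u\tilde{p}$, so $r\beta^{-1}r=\beta$. Thus:
\begin{equation*}
  \beta^{2}=(\beta r\beta^{-1})\,r\in W(\set{r},2),
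\end{equation*}
and consequently:
\begin{equation*}
  b:=\beta^{-2}\,\alpha^{-1}\beta^{2}\alpha\in W(\set{r},4).
\end{equation*}

We now find a Hamiltonian which generates $b$. Put $K=2u\tilde{p}$. On $S^{2}\times\tilde{Y}$, the map $b$ lifts to $\phi_{K}^{-1}\phi_{K\circ\tilde{\alpha}}$. By \eqref{eq:composition}, this lift is the time-1 map of:
\begin{equation*}
  G_{t}=(K\circ\tilde{\alpha}-K)\circ\phi_{K}^{t}=2u\int_{0}^{u}\set{p,q}\big(\varphi_{q}^{s}\varphi_{p}^{2tu}(y))\,ds.
\end{equation*}
The last expression is invariant under deck transformations. It therefore defines a Hamiltonian on $M$, whose time-1 map is $b$.

Both flows preserve the volume of $Y$. For fixed $u$, the mean of $G_{t}$ over $Y$ is thus $2\lambda u^{2}$, and so $\mean{G_{t}-2\lambda u^{2}}=0$. For either sign of $u$, the value of $G_{t}$ is $2u^{2}$ times an average of values of $\set{p,q}$. Hence:
\begin{equation*}
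  G_{t}-2\lambda u^{2}\le2u^{2}\delta\le\delta/2.
\end{equation*}
It follows that $\ell^{+}(G-2\lambda u^{2})\le\delta/2$, and \ref{D3} gives the result.\hfill$\square$

\appendix

\section{Elementary estimates in Hofer geometry}
\label{sec:appendix}

This appendix collects the standard facts used above; see \cite{Pol01} for background.

\subsection{Composition formulas}

If $z$ is a symplectomorphism, then the paths:
\begin{equation*}
  \phi_{H}^{t}\phi_{K}^{t},\qquad(\phi_{K}^{t})^{-1}\phi_{H}^{t},\qquad z^{-1}\phi_{H}^{t}z
\end{equation*}
are generated respectively by:
\begin{equation}\label{eq:composition}
  H_{t}+K_{t}\circ(\phi_{H}^{t})^{-1},\qquad(H_{t}-K_{t})\circ\phi_{K}^{t},\qquad H_{t}\circ z.
\end{equation}
These formulas hold on any symplectic manifold, provided the flows are complete. On a closed manifold, composing a function with a symplectomorphism preserves its maximum, minimum and mean. This proves \ref{D1} and \ref{D3}.

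Left invariance of $d^{+}$ is immediate, right invariance follows from conjugation invariance of $\rho^{+}$, and the triangle inequality follows from subadditivity. Passing from $\phi\phi'$ to $\psi\psi'$ through $\psi\phi'$ gives the product inequality in \ref{D2}. The same reasoning applies to $d$.

\subsection{Commutators with displaceable support}

A commutator $[f,h]=fhf^{-1}h^{-1}$ satisfies $\norm{[f,h]}\le2\min\set{\norm{f},\norm{h}}$, by \ref{D1}. The following consequence is due to Eliashberg and Polterovich \cite{ElP93}.

\begin{lemma}\label{lemma:EP}
  Let $f,h,\psi$ be Hamiltonian diffeomorphisms. If $f$ and $h$ are supported in a set $V$ with $\psi(V)\cap V=\emptyset$, then $d(f,hfh^{-1})\le4\norm{\psi}$.
\end{lemma}
\begin{proof}
  The map $\psi f^{-1}\psi^{-1}$ is supported in $\psi(V)$, so it commutes with $h$. Hence $[f,h]=[[f,\psi],h]$, and:
  \begin{equation*}
    d(f,hfh^{-1})=\norm{[f,h]}\le2\norm{[f,\psi]}\le4\norm{\psi}.\qedhere
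  \end{equation*}
\end{proof}

\begin{thebibliography}{CGHS24}

\bibitem[Ban78]{Ban78}
A.~Banyaga.
\newblock Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique.
\newblock {\em Comment. Math. Helv.}, 53:174--227, 1978.

\bibitem[BFPS24]{BFPS24}
L.~Buhovsky, B.~Feuerstein, L.~Polterovich, and E.~Shelukhin.
\newblock A dichotomy for the Hofer growth of area preserving maps on the sphere via symmetrization.
\newblock arXiv preprint, 2024.

\bibitem[CGHS24]{CGHS24}
D.~Cristofaro-Gardiner, V.~Humili\`ere, and S.~Seyfaddini.
\newblock PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric.
\newblock {\em J. Eur. Math. Soc.}, 26, 2024.

\bibitem[CZ24]{CZ24}
D.~Cant and J.~Zhang.
\newblock On the spectral capacity of submanifolds.
\newblock arXiv preprint, September 2024.

\bibitem[Edt25]{Edt25}
O.~Edtmair.
\newblock Packing stability and the subleading asymptotics of symplectic Weyl laws.
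\newblock arXiv preprint, 2025.

\bibitem[ElP93]{ElP93}
Y.~Eliashberg and L.~Polterovich.
\newblock Bi-invariant metrics on the group of Hamiltonian diffeomorphisms.
\newblock {\em Internat. J. Math.}, 4(5):727--738, 1993.

\bibitem[EnP09]{EnP09}
M.~Entov and L.~Polterovich.
\newblock Rigid subsets of symplectic manifolds.
\newblock {\em Compositio Math.}, 145(3):773--826, 2009.

\bibitem[G\"ur08]{Gur08}
B.~Z. G\"urel.
\newblock Totally non-coisotropic displacement and its applications to Hamiltonian dynamics.
\newblock {\em Commun. Contemp. Math.}, 10(6):1103--1128, 2008.

\bibitem[Hof90]{Hof90}
H.~Hofer.
\newblock On the topological properties of symplectic maps.
\newblock {\em Proc. Roy. Soc. Edinburgh Sect. A}, 115:25--38, 1990.

\bibitem[LS94]{LS94}
F.~Laudenbach and J.-C. Sikorav.
\newblock Hamiltonian disjunction and limits of Lagrangian submanifolds.
\newblock {\em Int. Math. Res. Not.}, 1994(4):161--168, 1994.

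\bibitem[McD02]{McD02}
D.~McDuff.
\newblock Geometric variants of the Hofer norm.
\newblock {\em J. Symplectic Geom.}, 1(2):197--252, 2002.

\bibitem[Oh05]{Oh05}
Y.-G. Oh.
\newblock Spectral invariants, analysis of the Floer moduli space, and geometry of the Hamiltonian diffeomorphism group.
\newblock {\em Duke Math. J.}, 130(2):199--295, 2005.

\bibitem[Ost03]{Ost03}
Y.~Ostrover.
\newblock A comparison of Hofer's metrics on Hamiltonian diffeomorphisms and Lagrangian submanifolds.
\newblock {\em Commun. Contemp. Math.}, 5(5):803--811, 2003.

\bibitem[Pol98]{Pol98}
L.~Polterovich.
\newblock Hofer's diameter and Lagrangian intersections.
\newblock {\em Int. Math. Res. Not.}, 1998(4):217--223, 1998.

\bibitem[Pol01]{Pol01}
L.~Polterovich.
\newblock {\em The geometry of the group of symplectic diffeomorphisms}.
\newblock Lectures in Mathematics ETH Z\"urich. Birkh\"auser, 2001.

\bibitem[PS23]{PS23}
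L.~Polterovich and E.~Shelukhin.
\newblock Lagrangian configurations and Hamiltonian maps.
\newblock {\em Compositio Math.}, 159:2483--2520, 2023.

\bibitem[Sch00]{Sch00}
M.~Schwarz.
\newblock On the action spectrum for closed symplectically aspherical manifolds.
\newblock {\em Pacific J. Math.}, 193:419--461, 2000.

\bibitem[Sik90]{Sik90}
J.-C. Sikorav.
\newblock {\em Syst\`emes hamiltoniens et topologie symplectique}.
\newblock ETS Editrice, Pisa, 1990.

\bibitem[Tra95]{Tra95}
L.~Traynor.
\newblock Symplectic packing constructions.
\newblock {\em J. Differential Geom.}, 42(2):411--429, 1995.

\bibitem[Vit92]{Vit92}
C.~Viterbo.
\newblock Symplectic topology as the geometry of generating functions.
\newblock {\em Math. Ann.}, 292:685--710, 1992.

\end{thebibliography}
\end{document}
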